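\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defn}[prop]{Definition}

\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{ex}[prop]{Example}

\def\co{\colon\thinspace}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\rmd}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\rmi}{\mathrm i}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\hW}{\hat{W}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Weinstein structures via holomorphic foliations]
{Weinstein structures and regularity of Lagrangian discs
via holomorphic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}


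\begin{abstract}
  We prove that every $4$-dimensional Liouville domain that embeds
  symplectically into $\R^4$ is homotopic to a Weinstein domain,
  uniquely up to Weinstein homotopy, and that every Lagrangian slice disc
  in the standard $4$-ball is regular.
  Both results hold in the complement of any symplectic sphere of
  non-negative self-intersection in a closed symplectic $4$-manifold.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction\label{sec:intro}}

Convexity of the boundary of a symplectic manifold does not by itself
provide a decomposition into Weinstein handles.
McDuff \cite{mcd91} found $4$-dimensional Liouville domains with two
boundary components, and these cannot be Weinstein.
Ghiggini \cite{ghi05} and Bowden \cite{bow12} constructed connected contact
$3$-manifolds that have a strong, resp.\ an exact, filling
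but no Stein filling.

Positive results in dimension $4$ begin with the work of
Gromov \cite{gro85} and Eliashberg \cite{eli90} on the $3$-sphere,
cf.\ \cite[Chapter 16]{ce12}.
Wendl \cite{wen10} showed that all minimal strong fillings of
planar contact manifolds can be deformed to Stein fillings.
This was extended to weak fillings by Niederkr\"uger--Wendl \cite{nw11},
and to certain spinal open books, together with a uniqueness statement,
by Lisi--Van Horn-Morris--Wendl \cite{lvw}.
These arguments start from a special decomposition of the boundary.
A general contact type hypersurface in $\R^4$ is not given with one.
Mark--Tosun \cite{mt22} obtained restrictions on the topology of
such hypersurfaces, but to our knowledge it has been open
whether the domains they bound are Weinstein.

The relative form of the question is due to
Eliashberg--Ganatra--Lazarev \cite[Problem 2.5]{egl20}.
They call a Lagrangian submanifold {\it regular}
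if it becomes tangent to the Liouville vector field
after a Weinstein homotopy,
and they ask whether exact Lagrangians are regular.
Dimitroglou Rizell--Golovko \cite{drg} found non-regular concordances.
For fillings the basic case is that of discs in the $4$-ball.
The unknot is covered by Eliashberg--Polterovich \cite{ep96},
and decomposable discs are regular by Conway--Etnyre--Tosun \cite{cet21}.
It follows from Boileau--Orevkov \cite{bo01}
that Lagrangian slice knots are smoothly ribbon.
Whether they bound regular discs is one of the open steps in the
symplectic slice-ribbon problem laid out by Breen \cite[Section 2]{bre}.
For recent work on regular Lagrangians in dimension $4$ see \cite{bz,brw}.

Our approach is related to the {\it degree method},
which originates in the Eliashberg--Floer--McDuff theorem \cite{mcd91}
and was developed by Barth--Geiges--Zehmisch \cite{bgz19}
and Kwon--Wiegand--Zehmisch \cite{kwz}.
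One places the unknown manifold inside a model whose end is filled by
standard holomorphic curves.
The evaluation map on the resulting moduli space is proper of degree $1$,
and this restricts the topology of the unknown manifold.

In this paper we use the evaluation map to construct
plurisubharmonic functions.
We find that convex domains in $\R^4$ are Weinstein up to deformation
(Theorem \ref{thm:main}),
and that all Lagrangian slice discs in the $4$-ball are regular
(Theorem \ref{thm:discs}).
In dimension $4$ the evaluation map yields the
Gromov--McDuff foliation \cite{gro85,mcd90},
and hence many Levi-flat hypersurfaces.
We show that these can be bent to strictly pseudoconvex barriers
for an arbitrary tame almost complex structure,
so that no information about the boundary is needed.
The passage from Levi-flat or holomorphic foliations to
plurisubharmonic functions has precedents in
\cite[Chapter 16]{ce12} and \cite{lvw}.
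We combine it with a duality argument of the kind introduced by
Sullivan \cite{sul76}.
For complex manifolds this duality and the associated local maximum sets
are known from S{\l}odkowski \cite{slo86} and Sibony \cite{sib18}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Caps and convexity\label{sec:caps}}

Throughout, $(W,\omega)$ is a compact symplectic $4$-manifold
with boundary, oriented by $\omega^2$.

\subsection{Fillings\label{subsec:fillings}}

Let $\xi$ be a positive, cooriented contact structure on $\partial W$.
Then $(W,\omega)$ is a {\bf weak filling} of $\xi$ if $\omega|_{\xi}>0$.
It is a {\bf strong filling} if near $\partial W$ the form $\omega$
has a primitive that restricts to a contact form for $\xi$.
It is {\bf minimal} if $\Int W$ contains no embedded symplectic sphere
of self-intersection $-1$.

A global primitive $\lambda$ of $\omega$ is a {\bf Liouville form}
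if the vector field $Y$ given by $i_Y\omega=\lambda$
points out of $W$ along $\partial W$.
A {\bf Lyapunov function} is a function $\varphi$ on $W$
that has $\partial W$ as its regular maximal level set and satisfies
\[
\rmd\varphi(Y)\geq\delta\big(|Y|^2+|\rmd\varphi|^2\big)
\]
for some metric and some $\delta>0$.
If $\varphi$ is Morse, then $(\lambda,\varphi)$
is a {\bf Weinstein structure}.
A {\bf Weinstein homotopy} is a smooth path of such pairs
in which birth-death critical points are allowed.
Every Weinstein structure is homotopic to one that comes from
a Stein structure \cite[Theorem 1.1(a)]{ce12}.

\subsection{A sphere in the complement\label{subsec:sphere}}

\begin{defn}
\label{defn:capped}
 We call $(W,\omega)$ {\bf sphere capped} if it embeds symplectically
 into $\hW\setminus S$, where $(\hW,\Omega)$ is a closed, connected
 symplectic $4$-manifold and $S\subset\hW$ is an embedded
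 symplectic sphere with $S\cdot S\geq0$.
\end{defn}

The embedding need not be exact.
The property passes to subdomains and is preserved by rescaling $\omega$.

\begin{ex}
\label{ex:r4}
 A compact domain in the standard symplectic $\R^4$ lies in a polydisc.
 It therefore embeds into the complement of $S^2\times\{\infty\}$
 in a sufficiently large $S^2\times S^2$, and is sphere capped.
\end{ex}

\begin{ex}
\label{ex:planar}
 Every weak filling of a planar contact manifold is sphere capped.
 One closes it up with Eliashberg's cap \cite{eli04}
 and takes for $S$ a capped-off page, see Etnyre \cite{etn04}.
\end{ex}

\subsection{Main theorems\label{subsec:main}}

\begin{thm}
\label{thm:main}
 Let $(W,\omega)$ be sphere capped.
 \begin{enumerate}
 \item[(i)]
  If $(W,\omega)$ is a minimal weak filling of $\xi$, then there is a
  Weinstein structure $(\mu,\varphi)$ on $W$ inducing $\xi$ such that
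  all forms $(1-s)\omega+s\,\rmd\mu$, $s\in[0,1]$,
  define weak fillings of $\xi$.
  They define strong fillings if $\omega$ does.
 \item[(ii)]
  If $\lambda$ is a Liouville form for $\omega$, then there is a function
  $f$ supported in $\Int W$ such that $\lambda+\rmd f$
  is part of a Weinstein structure.
 \item[(iii)]
  Let $\lambda_t$, $t\in[0,1]$, be a path of Liouville forms,
  stationary near $t=0,1$, with $\rmd\lambda_0=\omega$.
  Let $(\lambda_0,\varphi_0)$ and $(\lambda_1,\varphi_1)$
  be Weinstein structures.
  Then these are joined by a Weinstein homotopy
  $(\lambda_t+\rmd f_t,\varphi_t)$,
  where the $f_t$ are supported in $\Int W$ and $f_0=f_1=0$.
 \end{enumerate}
\end{thm}

A {\bf Lagrangian slice disc} in a Liouville domain is a properly embedded
Lagrangian disc to which $Y$ is tangent near the boundary.
Its boundary is a Legendrian knot.

\begin{thm}
\label{thm:discs}
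 Let $(V,\lambda,\varphi)$ be a sphere capped Weinstein domain,
 for instance the standard $4$-ball.
 Then every finite disjoint union $D\subset V$ of Lagrangian slice discs
 is regular.
 More precisely, there is a Weinstein homotopy
 $(\lambda+\rmd f_t,\varphi_t)$ starting at $(\lambda,\varphi)$,
 with $f_t$ supported in $\Int V$,
 at whose end each component of $D$ is the unstable manifold
 of a critical point of index $2$.
\end{thm}

\subsection{Comments on the theorems\label{subsec:comments}}

Part (i) has the following consequences.
The second one contains Wendl's theorem \cite{wen10}
as the case of a trivial cobordism.

\begin{cor}
\label{cor:stein}
 The following are deformation equivalent,
 through strong fillings, to Stein domains:
 \begin{enumerate}
 \item[(a)]
  the domain bounded by any closed, connected hypersurface
  of contact type in $\R^4$;
 \item[(b)]
  any minimal strong filling of a contact $3$-manifold that is
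  the concave end of a strong symplectic cobordism
  whose convex end is planar.
 \end{enumerate}
\end{cor}

\begin{proof}
 In (a) let $W$ be the domain and $\alpha$ the contact form.
 On $\partial W$ the form $\alpha$ differs from a global primitive
 of $\omega$ by a closed form.
 Hence $\int_{\partial W}\alpha\wedge\rmd\alpha=\int_W\omega^2>0$,
 and $W$ is a strong filling.
 It is minimal by exactness and sphere capped by Example \ref{ex:r4}.
 In (b) we glue the rescaled filling to the cobordism
 and use Example \ref{ex:planar}.
\end{proof}

For example, (b) applies to contact $(+1)$-surgery on any Legendrian link
in the standard $S^3$, because Weinstein handles undo the surgery.
For these contact manifolds strong and Stein fillability are equivalent.

\begin{rem}
 Theorem \ref{thm:discs} removes the regularity hypothesis from
 known results on slice discs in the $4$-ball.
 All of them have the handle presentation of \cite[Theorem 1.10]{cet21}.
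 By \cite{bre}, if $\Lambda$ is Lagrangian slice, then there is a
 decomposable concordance from the once stabilised standard unknot
 to the stabilisation of $\Lambda$ of the same sign.
\end{rem}

\begin{rem}
 The examples in \cite{mcd91,ghi05,bow12} show that
 Theorem \ref{thm:main} needs a hypothesis on $W$.
 We make no claim about cobordisms with a concave end,
 nor about Lagrangian fillings other than discs.
 Discs are special in that their exteriors have convex boundary.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Degree one and potentials\label{sec:idea}}

In this section we fix the setting and outline the argument.

\subsection{The model end\label{subsec:setting}}

Let $W\subset\hW\setminus S$ be as in Definition \ref{defn:capped}.
We perform small symplectic blow-ups, away from $W$,
at $S\cdot S$ points of $S$, and pass to the proper transform.
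So we may assume that the class $F:=[S]$ satisfies
\[
F\cdot F=0\,,\qquad c_1(F)=2\,.
\]
An almost complex structure $J$ on $\hW$ is {\bf admissible}
if it is tamed by $\Omega$ and $S$ is $J$-holomorphic.
Because $W$ and $S$ are disjoint,
{\it every} $\omega$-tame almost complex structure on $W$
has an admissible extension.

\subsection{Levels as barriers\label{subsec:outline}}

The sphere $S$ is analogous to the standard discs of \cite{kwz}.
In Section \ref{sec:moduli} we show that, off finitely many curves,
the evaluation map for spheres in the class $F$
is proper of degree $1$, and in fact a diffeomorphism.
A function on the moduli space thus becomes a function on an open part
of $\hW$ whose regular level sets are Levi-flat.
The model to keep in mind is the family of discs
$\D\times\{s+\rmi t\}\subset\C^2$
together with the level $t$ of their Lagrangian boundary condition.

If $W$ carried no strictly plurisubharmonic function,
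it would contain a compact set $K$ on which such functions have
no local maxima (Section \ref{sec:levi}).
The spheres coming from $S$ must eventually touch $K$.
At a sphere where this happens we bend a Levi-flat level set
and obtain a local maximum after all (Section \ref{sec:potentials}).
The resulting potentials give the Weinstein structures in
Sections \ref{sec:weinstein} and \ref{sec:discs}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A moduli space of spheres\label{sec:moduli}}

Let $J$ be admissible.
The content of this section goes back to \cite{gro85,mcd90}.
We include the argument because $J$ is not assumed to be generic.

\subsection{Standard facts\label{subsec:facts}}

Besides Gromov compactness we use the following results,
see \cite{ms12,wen18}.
Simple $J$-holomorphic spheres are identified with their images.
\begin{enumerate}
\item[(h${}_1$)]
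 Two distinct simple spheres meet in finitely many points,
 each of which counts positively.
 A simple sphere $C$ is embedded outside a finite set and satisfies
 $C\cdot C\geq c_1(C)-2$, with equality if and only if it is embedded.
\item[(h${}_2$)]
 An embedded sphere with $C\cdot C=0$ is Fredholm regular,
 and the spheres near it form a smooth $2$-parameter family
 that foliates a neighbourhood of $C$ \cite{hls97}.
\item[(h${}_3$)]
 A closed, connected symplectic $4$-manifold that contains an embedded
 symplectic sphere of non-negative self-intersection is a blow-up of
 $\C P^2$ or of a ruled surface \cite{mcd90}.
 In particular, $b_2^+(\hW)=1$.
\end{enumerate}

\subsection{Bubbles\label{subsec:bubbles}}

By a {\bf bubble} we mean a simple $J$-holomorphic sphere $C$
with $C\cdot F=0$ and $\Omega(C)<\Omega(F)$.
Denote the union of all bubbles by $N$.

\begin{lem}
\label{lem:bubbles}
 Every bubble has negative self-intersection,
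 and there are only finitely many bubbles.
\end{lem}

\begin{proof}
 Suppose that $C\cdot C\geq0$.
 By (h${}_3$) the intersection form is negative semi-definite on
 $F^{\perp}\subset H_2(\hW;\R)$, with null space $\R F$.
 Hence $[C]=aF$, and comparing areas gives $0<a<1$.
 But then $c_1(C)=2a$ is not an even integer although $C\cdot C=0$.
 This contradicts $c_1(C)\equiv C\cdot C$ mod $2$.

 It follows from (h${}_1$) that distinct bubbles are not homologous.
 By Gromov compactness only finitely many classes
 contain $J$-holomorphic spheres of area less than $\Omega(F)$.
\end{proof}

Consequently, $N$ is compact and $\hW\setminus N$ is connected.
There is a finite set $N_0\subset N$ such that $N\setminus N_0$
is an embedded $J$-holomorphic surface,
and the closure of each of its components is a bubble.

\subsection{The evaluation map\label{subsec:ev}}

Let $\MM$ be the {\bf moduli space} of unparametrised simple
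$J$-holomorphic spheres in the class $F$.
By (h${}_1$) its elements are embedded, pairwise disjoint,
and disjoint from $N$.
By (h${}_2$) it is a smooth surface.
The spheres with one marked point form an $S^2$-bundle
$\MM_1\rightarrow\MM$, and evaluation at the marked point
\[
\ev\co\MM_1\longrightarrow\hW\setminus N
\]
is an injective local diffeomorphism.

\begin{prop}
\label{prop:degree}
 The map $\ev$ is proper of degree $1$, and hence a diffeomorphism.
 In particular, $\MM$ is connected and there is a proper submersion
 \[
 \pi\co\hW\setminus N\longrightarrow\MM
 \]
 whose fibres are the spheres in $\MM$.
\end{prop}

\begin{proof}
 Consider a sequence in $\MM$ without convergent subsequence.
 A subsequence Gromov converges to a stable map
 whose underlying simple spheres $C_j$ satisfy
 \[
 F=\sum m_j[C_j]\,,\qquad m_j\geq1\,,\qquad\sum m_j\geq2\,.
 \]
 Each $C_j$ has smaller area than $S$.
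 So $C_j\neq S$, and $C_j\cdot F\geq0$ by (h${}_1$).
 Now $F\cdot F=0$ forces $C_j\cdot F=0$ for all $j$,
 which means that the limit lies in $N$.
 This proves properness.
 The target of $\ev$ is connected
 and a point of $S$ has exactly one preimage.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Levi forms and local maxima\label{sec:levi}}

\subsection{Levi forms\label{subsec:leviform}}

For a smooth function $\varphi$ we write
\[
\lambda_{\varphi}:=-\rmd\varphi\circ J\,,\qquad
\omega_{\varphi}:=\rmd\lambda_{\varphi}\,,\qquad
L_{\varphi}(v):=\omega_{\varphi}(v,Jv)\,.
\]
The function is {\bf strictly plurisubharmonic} at $p$
if the quadratic form $L_{\varphi}$ is positive definite at $p$.
This is an open condition.
For $\chi\co\R\rightarrow\R$ we have
$\omega_{\chi\circ\varphi}=
\chi'\omega_{\varphi}+\chi''\rmd\varphi\wedge\lambda_{\varphi}$,
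so that
\begin{equation}
\label{eq:chain}
L_{\chi\circ\varphi}(v)=
\chi'L_{\varphi}(v)+\chi''\big(\rmd\varphi(v)^2+\rmd\varphi(Jv)^2\big)\,.
\end{equation}
At a critical point of $\varphi$ with Hessian $H$ we have
\begin{equation}
\label{eq:hess}
L_{\varphi}(v)=H(v,v)+H(Jv,Jv)\,.
\end{equation}

Pseudoconvexity of the level sets of a function $\rho$
is measured by the $4$-form
\[
\Theta(\rho):=\rmd\rho\wedge\lambda_{\rho}\wedge\omega_{\rho}\,.
\]
At a regular point of $\rho$ choose a basis $n,Jn,v,Jv$ with $v$
in the complex line $\xi_{\rho}:=\ker\rmd\rho\cap\ker\lambda_{\rho}$.
For every $2$-form $\sigma$,
\begin{equation}
\label{eq:wedge}
(\rmd\rho\wedge\lambda_{\rho}\wedge\sigma)(n,Jn,v,Jv)=
\big(\rmd\rho(n)^2+\rmd\rho(Jn)^2\big)\,\sigma(v,Jv)\,.
\end{equation}
So $\Theta(\rho)>0$ says that $\rmd\rho\neq0$
and that $L_{\rho}$ is positive on $\xi_{\rho}$.
The bracket in \eqref{eq:chain} is a semi-definite form
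with null space $\xi_{\varphi}$.
Therefore
\begin{equation}
\label{eq:exp}
\Theta(\rho)>0\text{ at }p
\quad\Longrightarrow\quad
\rme^{\kappa\rho}
\text{ is strictly plurisubharmonic at $p$ for }\kappa\gg0\,,
\end{equation}
and $\kappa$ can be chosen uniformly on compact sets.

\subsection{Duality\label{subsec:duality}}

\begin{defn}
 A non-empty compact set $K\subset\hW$ is a {\bf local maximum set}
 if the following holds for all $p\in K$:
 Whenever $\varphi$ is defined near $p$ and strictly plurisubharmonic
 at $p$, the restriction $\varphi|_K$ does not have a local maximum at $p$.
\end{defn}

\begin{lem}
\label{lem:duality}
 Let $A\subset\hW$ be compact.
 If no smooth function on $\hW$ is strictly plurisubharmonic
 at all points of $A$, then $A$ contains a local maximum set.
\end{lem}

\begin{proof}
 Let $E$ be the unit sphere bundle of $T\hW|_A$.
 The functions $L_{\psi}|_E$, $\psi\in C^{\infty}(\hW)$,
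 form a linear subspace of $C^0(E)$ that misses
 the open convex cone of positive functions.
 The theorems of Hahn--Banach and Riesz yield
 a probability measure $m$ on $E$ with
 \begin{equation}
 \label{eq:measure}
 \int_EL_{\psi}\,\rmd m=0\qquad\text{for all }\psi\in C^{\infty}(\hW)\,.
 \end{equation}
 Let $K\subset A$ be the projection of $\supp m$.

 Suppose that $\varphi$ is strictly plurisubharmonic at $p\in K$
 and that $\varphi|_K$ has a local maximum at $p$, with $\varphi(p)=0$.
 Subtract a small multiple of the squared coordinate distance to $p$.
 Then there is a closed ball $B$ about $p$ on which $\varphi$ is
 strictly plurisubharmonic and such that
 $\varphi<0$ on $(K\cap B)\setminus\{p\}$.
 For small $c>0$ the compact set $K':=K\cap B\cap\{\varphi\geq-c\}$
 lies in $\Int B$.

 Choose a smooth convex function $\chi$ that vanishes on $(-\infty,-c]$
 and has $\chi'>0$ on $(-c,\infty)$.
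 Let $\psi$ be the product of $\chi\circ\varphi$ with a cut-off function
 that is supported in $\Int B$ and equals $1$ near $K'$.
 Then $\psi=\chi\circ\varphi$ near $K'$,
 and $\psi$ vanishes near each point of $K\setminus K'$.
 By \eqref{eq:chain} the continuous function $L_{\psi}$ is
 non-negative on $\supp m$.
 It is positive on the fibre over $p$, which meets $\supp m$.
 This contradicts \eqref{eq:measure}.
\end{proof}

\subsection{First contact\label{subsec:touch}}

\begin{lem}
\label{lem:touch}
 Let $\Sigma$ be a connected surface without boundary
 and $T\subset\Sigma$ a closed subset with $\emptyset\neq T\neq\Sigma$.
 Then there are a point $a\in T$ and a smooth function $f$ near $a$
 such that $f(a)=0$, $\rmd f_a\neq0$, and $f<0$ on $T\setminus\{a\}$.
\end{lem}

\begin{proof}
 Work in a chart about a boundary point of $T$
 and choose $x\notin T$ close to that point.
 Let $a\in T$ be a point nearest to $x$,
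 and let $y$ be the midpoint of $x$ and $a$.
 Put $f(z)=|a-y|^2-|z-y|^2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Existence of potentials\label{sec:potentials}}

\subsection{Bending the levels\label{subsec:bending}}

The following proposition is the main step.

\begin{prop}
\label{prop:psh}
 Let $J$ be admissible and let $A\subset\hW\setminus S$ be a compact set
 that contains neither a bubble nor a sphere from $\MM$.
 Then there is a smooth function on $\hW$ that is
 strictly plurisubharmonic at all points of $A$.
\end{prop}

\begin{proof}
 Otherwise $A$ contains a local maximum set $K$
 by Lemma \ref{lem:duality}.

 {\it Step 1: $K\subset N$.}
 Suppose not.
 By Proposition \ref{prop:degree} the set $T:=\pi(K\setminus N)$
 is a non-empty closed subset of the connected surface $\MM$.
 It does not contain the point $S\in\MM$.
 Take $a$ and $f$ from Lemma \ref{lem:touch} and set
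 \[
 C:=\pi^{-1}(a)\,,\qquad K_0:=K\cap C\,,\qquad\rho:=f\circ\pi\,.
 \]
 We have $\emptyset\neq K_0\neq C$.
 The complement of a point in $C$ is a plane,
 so there is a smooth function $g$ on $\hW$
 such that $g|_C$ has no critical point on $K_0$.
 Choose a compact neighbourhood $U$ of $K_0$ in the domain of $\rho$
 such that
 \begin{enumerate}
 \item
  $\rmd\rho\neq0$ and $\rmd g|_{\ker T\pi}\neq0$ at all points of $U$, and
 \item
  $\rho<0$ on $(K\cap U)\setminus K_0$.
 \end{enumerate}

 The fibres of $\pi$ are holomorphic and $\rho$ is constant on them.
 Thus $\xi_{\rho}=\ker T\pi$ on $U$, and $\lambda_{\rho}$
 pulls back to zero on each fibre.
 The same then holds for $\omega_{\rho}$.
 By \eqref{eq:wedge} we have $\Theta(\rho)=0$ on $U$.
 For any smooth function $h$ it follows that
 \[
 \Theta(\rho+\varepsilon h)=\varepsilon P(h)+O(\varepsilon^2)
 \]
 uniformly on $U$, where
 \[
 P(h):=
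 \rmd h\wedge\lambda_{\rho}\wedge\omega_{\rho}
 +\rmd\rho\wedge\lambda_h\wedge\omega_{\rho}
 +\rmd\rho\wedge\lambda_{\rho}\wedge\omega_h\,.
 \]
 For $h=\rme^{kg}$ the chain rule gives
 \[
 P(h)=kh\Big(
 P(g)+k\,\rmd\rho\wedge\lambda_{\rho}\wedge\rmd g\wedge\lambda_g
 \Big)\,.
 \]
 Since $(\rmd g\wedge\lambda_g)(v,Jv)=\rmd g(v)^2+\rmd g(Jv)^2$,
 the last $4$-form is positive on $U$
 by condition (1) and formula \eqref{eq:wedge}.
 Fix $k>0$ so large that $P(h)>0$ on $U$.
 Then $\Theta(\rho+\varepsilon h)>0$ on $U$ for all small $\varepsilon>0$.

 The function $\rho$ vanishes on $K_0$, and by condition (2)
 it is bounded above by a negative constant on $K\cap\partial U$.
 For small $\varepsilon$ the maximum of $\rho+\varepsilon h$ over $K\cap U$
 is therefore attained at a point $p\in\Int U$.
 By \eqref{eq:exp} the function $\rme^{\kappa(\rho+\varepsilon h)}$
 is strictly plurisubharmonic at $p$ for large $\kappa$.
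 Its restriction to $K$ has a local maximum at $p$, a contradiction.

 {\it Step 2: $K\subset N_0$.}
 Suppose that $K$ meets a component $\Sigma$ of $N\setminus N_0$.
 As $K$ is closed and contains no bubble, $K\cap\Sigma\neq\Sigma$.
 Apply Lemma \ref{lem:touch} to $T=K\cap\Sigma$
 and extend $f$ to a neighbourhood of $a$ in $\hW$.
 By \eqref{eq:chain} the Levi form of $\rme^{kf}$
 is positive on $T_a\Sigma$ for large $k$.
 Let $w$ be an $\R^2$-valued submersion near $a$ with zero set $\Sigma$.
 By \eqref{eq:hess} the Levi form of $|w|^2$ at $a$ is
 positive semi-definite with null space $T_a\Sigma$.
 Hence $\rme^{kf}+\kappa|w|^2$ is strictly plurisubharmonic at $a$
 for large $\kappa$.
 By Step 1 we have $K\subset\Sigma$ near $a$,
 so the restriction of this function to $K$ has a local maximum at $a$.
 This is again a contradiction.

 {\it Step 3.}
 Now $K$ is finite, so every function on $K$
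 has a local maximum at each $p\in K$.
 But the squared coordinate distance to $p$ is
 strictly plurisubharmonic at $p$ by \eqref{eq:hess}.
\end{proof}

An exact symplectic manifold contains no non-constant holomorphic sphere.
With Section \ref{subsec:setting} we obtain:

\begin{cor}
\label{cor:psh}
 If $(W,\omega)$ is sphere capped and $\omega$ is exact,
 then every $\omega$-tame almost complex structure on $W$
 admits a strictly plurisubharmonic function.
 \qed
\end{cor}

\subsection{Boundary values\label{subsec:boundary}}

Let $r$ be a strictly plurisubharmonic function on a collar of $\partial W$
that has $\partial W=\{r=1\}$ as its regular maximal level set.
Denote by $\PP(J,r)$ the convex set of all
strictly plurisubharmonic functions on $W$
that agree with $r$ near $\partial W$.
By \eqref{eq:hess} such functions have no local maximum in $\Int W$.

\begin{lem}
\label{lem:boundary}
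 If $W$ admits a strictly plurisubharmonic function $\psi$,
 then $\PP(J,r)$ is not empty.
\end{lem}

\begin{proof}
 Choose $\delta>0$ such that $\{r\geq1-3\delta\}$ is a compact collar.
 Let $\chi$ be smooth and convex, constant on $(-\infty,1-2\delta]$,
 and equal to the identity on $[1-\delta,\infty)$.
 Extend $\chi\circ r$ to $W$ by a constant.
 Its Levi form is non-negative by \eqref{eq:chain}.
 Let $\beta$ be a cut-off function that vanishes near $\partial W$
 and equals $1$ outside $\{r>1-\delta\}$.
 Then $\chi\circ r+\varepsilon\beta\psi$ is strictly plurisubharmonic
 outside $\{r\geq1-\delta\}$ for all $\varepsilon>0$,
 and on that compact set for small $\varepsilon$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The Weinstein homotopy type\label{sec:weinstein}}

\subsection{From potentials to Weinstein structures\label{subsec:topot}}

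Let $\varphi\in\PP(J,r)$.
The form $\omega_{\varphi}$ tames $J$ and is therefore symplectic.
The Liouville vector field $Y$ of $\lambda_{\varphi}$ satisfies
\[
\rmd\varphi(Y)=\lambda_{\varphi}(JY)=\omega_{\varphi}(Y,JY)\,.
\]
Moreover, $|Y|$ and $|\rmd\varphi|$ are comparable because
$i_Y\omega_{\varphi}=-\rmd\varphi\circ J$.
So $\lambda_{\varphi}$ is a Liouville form with Lyapunov function $\varphi$.
After a small perturbation inside $\PP(J,r)$ the function $\varphi$
is Morse, and $(\lambda_{\varphi},\varphi)$ is a Weinstein structure.

\begin{proof}[{\bf Proof of Theorem \ref{thm:main} (i)}]
 Since $\omega|_{\xi}>0$, there is an admissible $J$ with $J\xi=\xi$.
 Let $\rho$ be a defining function for $\partial W$
 that is negative on $\Int W$.
 The restriction of $\lambda_{\rho}$ to $T\partial W$ has kernel $\xi$.
 As $\xi$ is a positive contact structure,
 $\Theta(\rho)>0$ along $\partial W$.
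 By \eqref{eq:exp} the function $r=\rme^{\kappa\rho}$ is
 strictly plurisubharmonic near $\partial W$ for large $\kappa$.
 By the maximum principle,
 a non-constant holomorphic sphere in $W$ does not meet $\partial W$.

 The spheres of $\MM$ that are contained in $W$ therefore form
 an open and closed subset of $\MM$.
 This subset does not contain $S$,
 so it is empty by Proposition \ref{prop:degree}.

 To exclude bubbles we take $J$ generic on the complement of
 $S\cup\partial W$.
 Every bubble $C$ passes through this open set,
 so its Fredholm index $2c_1(C)-2$ is non-negative
 \cite[Chapter 3]{ms12}.
 Lemma \ref{lem:bubbles} and (h${}_1$) give
 \[
 -1\geq C\cdot C\geq c_1(C)-2\geq-1\,.
 \]
 Thus $C$ is an embedded symplectic sphere of self-intersection $-1$.
 By minimality it is not contained in $W$.

 Proposition \ref{prop:psh} and Lemma \ref{lem:boundary} now provide
 a Morse function $\varphi\in\PP(J,r)$.
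 Put $\mu=\lambda_{\varphi}$.
 The forms $(1-s)\omega+s\,\rmd\mu$ tame $J$,
 so they are symplectic and positive on $\xi$.
 In particular, $\mu$ restricts to a contact form for $\xi$
 with the given coorientation.
 If a primitive $\lambda$ of $\omega$ near $\partial W$ does the same,
 then so does $(1-s)\lambda+s\mu$.
\end{proof}

\subsection{Fixing the symplectic form\label{subsec:moser}}

We need two elementary observations.

First, let $\omega=\rmd\lambda$ and let $\varphi$ be a function
with $\rmd\varphi(Y)>0$ on some open set.
Define $X_{\varphi}$ by $i_{X_{\varphi}}\omega=-\rmd\varphi$,
so that $\omega(Y,X_{\varphi})>0$.
For $\omega$-compatible $J$ we have
$\lambda_{\varphi}(v)=\omega(X_{\varphi},Jv)$ and
$\lambda(v)=\omega(JY,Jv)$.
Hence
\begin{equation}
\label{eq:adapted}
\lambda=\lambda_{\varphi}
\quad\Longleftrightarrow\quad
JY=X_{\varphi}\,.
\end{equation}
A compatible $J$ with this property amounts to a compatible
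complex structure on the symplectic complement of the span of
$Y$ and $X_{\varphi}$.
So these $J$ are the sections of a bundle with contractible fibres.
This applies in particular to the {\bf collar function} $r$ of $\lambda$,
which is defined near $\partial W$ by $\rmd r(Y)=r$ and $r|_{\partial W}=1$.

Second, let $\mu_s$, $s\in[0,1]$, be Liouville forms
that do not depend on $s$ near $\partial W$.
Define $Z_s$ by $i_{Z_s}\rmd\mu_s=-\partial_s\mu_s$
and denote its flow by $G_s$.
Cartan's formula gives
\begin{equation}
\label{eq:moser}
G_1^*\mu_1=\mu_0+\rmd f\,,\qquad
f=\int_0^1G_s^*\big(\mu_s(Z_s)\big)\,\rmd s\,.
\end{equation}
Both $G_1$ and $f$ are supported in $\Int W$.
They depend smoothly on additional parameters,
and they are trivial if $\mu_s$ is constant in $s$.

\begin{proof}[{\bf Proof of Theorem \ref{thm:main} (ii)}]
 Let $r$ be the collar function of $\lambda$
 and choose a compatible $J$ on $W$
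 with $\lambda=\lambda_r$ near $\partial W$.
 There $\omega_r=\omega$, so $r$ is strictly plurisubharmonic.
 By Corollary \ref{cor:psh} and Lemma \ref{lem:boundary}
 there is a Morse function $\varphi\in\PP(J,r)$.
 The forms $\mu_s=(1-s)\lambda+s\lambda_{\varphi}$
 agree with $\lambda$ near $\partial W$,
 and their differentials tame $J$.
 By \eqref{eq:moser} the pull-back of $(\lambda_{\varphi},\varphi)$
 under $G_1$ is a Weinstein structure of the required form.
\end{proof}

\subsection{Paths\label{subsec:paths}}

Uniqueness rests on the convexity of $\PP(J,r)$
and on the fact that Corollary \ref{cor:psh} holds for all tame $J$.

\begin{proof}[{\bf Proof of Theorem \ref{thm:main} (iii)}]
 The completions of homotopic Liouville domains are symplectomorphic
 \cite[Proposition 11.8]{ce12}.
 So $(W,\rmd\lambda_t)$ embeds into the completion of $(W,\lambda_0)$,
 and the backward Liouville flow moves it into $W$
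 at the cost of a constant factor in the symplectic form.
 Hence each $(W,\rmd\lambda_t)$ is sphere capped.
 Let $r_t$ be the collar function of $\lambda_t$.

 It suffices to deform the path $\lambda_t$ into the path of
 Liouville forms of a Weinstein homotopy from $(\lambda_0,\varphi_0)$
 to $(\lambda_1,\varphi_1)$,
 by a deformation that is constant for $t=0,1$ and near $\partial W$.
 The claim then follows from \eqref{eq:moser} with $t$ as a parameter.

 We begin by normalising the end points.
 Adding a constant to $\varphi_i$, $i=0,1$,
 and changing it along the flow lines in a collar,
 we achieve $\varphi_i=r_i$ near $\partial W$.
 Next we use that any Weinstein structure can be made Stein
 near its critical points by a Weinstein homotopy
 supported near these points \cite[Section 12.4]{ce12}.
 Neither step changes the Liouville form near $\partial W$.
 We insert these homotopies together with their reverses
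 into the two intervals on which $\lambda_t$ is stationary.
 This is a deformation of the permitted kind,
 and it reduces the problem to normalised end points.
 For those, \eqref{eq:adapted} shows that the complex structures
 near the critical points extend to $\rmd\lambda_i$-compatible
 almost complex structures $J_i$ with
 \[
 \lambda_i=-\rmd\varphi_i\circ J_i\quad\text{on }W\,.
 \]
 In particular, $\varphi_i\in\PP(J_i,r_i)$.

 Join $J_0$ to $J_1$ by a smooth path of $\rmd\lambda_t$-compatible $J_t$
 with $\lambda_t=-\rmd r_t\circ J_t$ on a fixed collar of $\partial W$.
 All sets $\PP(J_t,r_t)$ are non-empty
 by Corollary \ref{cor:psh} and Lemma \ref{lem:boundary}.
 Let $\beta$ be supported in the collar and equal to $1$ near $\partial W$.
 If $\psi\in\PP(J_{\tau},r_{\tau})$, then
 \[
 \psi+\beta\cdot(r_t-r_{\tau})\in\PP(J_t,r_t)
 \]
 for all $t$ close to $\tau$.
 By convexity, a partition of unity on $[0,1]$ yields a smooth path
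 $\varphi_t\in\PP(J_t,r_t)$ with the given end points.
 We perturb it, relative to the end points and a neighbourhood of
 $\partial W$, so that all critical points are non-degenerate
 or of birth-death type.

 Put $\mu_t=-\rmd\varphi_t\circ J_t$.
 By Section \ref{subsec:topot} the pairs $(\mu_t,\varphi_t)$
 form a Weinstein homotopy.
 Both $\rmd\lambda_t$ and $\rmd\mu_t$ tame $J_t$,
 and $\mu_t=\lambda_t$ for $t=0,1$ and near $\partial W$.
 Therefore $(1-s)\lambda_t+s\mu_t$ is the desired deformation.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Lagrangian discs\label{sec:discs}}

Let $(V,\lambda,\varphi)$ and $D$ be as in Theorem \ref{thm:discs}.
It is known that the exterior of $D$ is a Liouville domain,
cf.\ \cite{cet21,egl20}.
We give the construction in the form that we need.
The notation is that for a single disc.
For several discs one works in disjoint neighbourhoods simultaneously.

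\subsection{A handle about the disc\label{subsec:handle}}

On $T^*\R^2$ with the symplectic form $\rmd p\wedge\rmd q$ consider
the primitive $\lambda_H$ and its Liouville vector field $Y_H$ given by
\[
\lambda_H=-2q\,\rmd p-p\,\rmd q\,,\qquad
Y_H=2q\,\partial_q-p\,\partial_p\,.
\]
The hypersurface $\{|q|=1\}$ is transverse to $Y_H$
and contains the Legendrian circle $\{|q|=1,\,p=0\}$.
A neighbourhood of this circle is strictly contactomorphic to
a neighbourhood of $\partial D$ in $\partial V$
\cite[Theorem 6.2.2]{gei08}.
Extend this identification along the backward Liouville flows.
Near $\partial D$ it then matches $\lambda$ with $\lambda_H$
and $D$ with $\{p=0\}$.
By the relative Lagrangian neighbourhood theorem,
its germ along $\partial D$ extends to a symplectic identification
of a neighbourhood of $D$ in $V$ with
\[
H=\big\{|q|\leq1,\ |p|\leq3\eta\big\}\,,\qquad D=H\cap\{p=0\}\,,
\]
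for some small $\eta>0$.

On $H$ we have $\lambda_H-\lambda=\rmd u$,
where $u$ vanishes near the connected set $H\cap\{|q|=1\}$.
Multiplying $u$ by a cut-off function of $|p|$,
we obtain a function $f'$ supported in $\Int V$ such that
\[
\lambda':=\lambda+\rmd f'
\]
equals $\lambda_H$ on $H\cap\{|p|\leq2\eta\}$.
Let $Y'$ be the Liouville vector field of $\lambda'$.

\subsection{A cobordism\label{subsec:cobordism}}

Choose a smooth function
$\tau\co\partial V\setminus\partial D\rightarrow(0,\infty)$
that equals $\ln(\eta/|p|)$ on $\{|q|=1,\ 0<|p|\leq\eta/2\}$.
From each $x\in\partial V\setminus\partial D$
follow $Y'$ backwards for the time $\tau(x)$.
These segments are pairwise disjoint.
Let $Q$ be their union together with $D$
and the disc $D':=\{q=0,\ |p|\leq\eta\}$.

The function $|q|\,|p|^2$ is invariant under $Y_H$.
So the segments that start at points with $0<|p|<\eta/2$,
together with $D$ and $D'$, make up the set
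\[
Q_0=\big\{|q|\leq1,\ |p|\leq\eta,\ |q|\,|p|^2<\eta^2/4\big\}\,.
\]
Their lower ends, together with $\partial D'$,
form the smooth hypersurface $\{|q|<1/4,\ |p|=\eta\}$.
It follows that $Q$ is a compact cobordism from a closed hypersurface
$M\subset\Int V$, which is transverse to $Y'$, to $\partial V$.
The closure $W$ of $V\setminus Q$ is a Liouville domain for $\lambda'$
with boundary $M$, and it is disjoint from $D$.

On $Q_0$ write $a=|q|^2$ and $b=|p|^2/\eta^2$.
Then $a,b\in[0,1]$ and $ab<1/4$.
The function
\[
g=\frac{a-b}{1-ab}
\qquad\text{satisfies}\qquad
\rmd g(Y')=\frac{4a(1-b^2)+2b(1-a^2)}{(1-ab)^2}\,.
\]
It equals $-1$ on $M$ and $1$ on $\partial V$.
The derivative $\rmd g(Y')$ is positive except at the origin.
There $g$ has a non-degenerate critical point of index $2$,
near which the Lyapunov inequality holds.
On $Q\setminus(D\cup D')$ we also have the function that increases
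from $-1$ to $1$ linearly in time along each segment.
Patch the two with a partition of unity that is constant along segments.
The result is a Morse function on $Q$ that is constant on $M$ and on
$\partial V$ and for which $Y'$ is gradient-like.
Its only critical point is the centre of $D$,
and the unstable manifold of that point is $D$.

\begin{proof}[{\bf Proof of Theorem \ref{thm:discs}}]
 As a subdomain of $V$, the Liouville domain $(W,\lambda')$
 is sphere capped.
 By Theorem \ref{thm:main} (ii) there is a function $f''$
 supported in $\Int W$ such that $\lambda'+\rmd f''$
 has a Morse Lyapunov function on $W$.
 Shift this function so that it equals $-1$ on $M$,
 join it to the function on $Q$ constructed above,
 and smooth the result along the flow lines near $M$.
 We obtain a Weinstein structure $(\lambda_1,\varphi_1)$ on $V$ with
 \[
 \lambda_1=\lambda+\rmd(f'+f'')\,,
 \]
 for which each component of $D$ is the unstable manifold
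 of a critical point of index $2$.

 Let $\sigma\co[0,1]\rightarrow[0,1]$ be smooth,
 equal to $0$ near $0$, and equal to $1$ near $1$.
 Theorem \ref{thm:main} (iii), applied on $V$ to the path
 $\lambda+\sigma(t)\,\rmd(f'+f'')$,
 gives the required Weinstein homotopy
 from $(\lambda,\varphi)$ to $(\lambda_1,\varphi_1)$.
 Along this homotopy the symplectic form is fixed,
 and so is the Liouville form near $\partial V$.
 Hence $D$ is Lagrangian with Legendrian boundary throughout.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
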